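\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remarks}[theorem]{Remarks}
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[]{\bf #1.}}{\hfill$\square$\end{trivlist}}
\newcommand{\Sub}[2]{\par\medskip\noindent{\bf #1}. {\it #2.}\par\medskip}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dc}{d^c}
\newcommand{\ddc}{dd^c}
\newcommand{\FS}{\omega_{\rm FS}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cW}{{\cal W}}

\title{Topological entropy of cohomologically hyperbolic\\ rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

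\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a dominant rational self-map of a complex projective manifold of dimension $k$. Assume that one of its dynamical degrees, $\lambda_s$, is larger than all the others. Guedj conjectured that the topological entropy of $f$ is $\log\lambda_s$.

We prove this for $s=1$ and for $s=k-1$. The case $s=k$ being known, the equality holds in dimensions $2$ and $3$, and in particular for all birational maps of the projective plane. We assume neither algebraic stability nor any condition on the orbits of the indeterminacy points. The entropy is approached on compact invariant sets which avoid any given subvariety.

The main estimate bounds the area that the images of a curve can have near a hypersurface. It comes from the duality method of Dinh and Sibony in value distribution theory.
\end{abstract}

\section{Introduction}

The topological entropy of a holomorphic self-map of a compact K\"ahler manifold is determined by its action on cohomology. The upper bound is due to Gromov \cite{Gromov} and the lower bound to Yomdin \cite{Yomdin}. A variety such as $\PP^k$ has many more rational self-maps than holomorphic ones. For these, Yomdin's argument breaks down, because the derivative is unbounded near the indeterminacy set. One is led to the following question.

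\medskip
{\it Let $f$ be a dominant rational self-map of a projective manifold $X$. Under which conditions is the growth of the degrees of $f^n$ accounted for by distinct orbits which stay away from the indeterminacy set?}
\medskip

Let $k$ be the dimension of $X$, $\omega$ a K\"ahler form, and $I(f)$ the indeterminacy set of $f$. The {\it dynamical degrees} of $f$ are
$$\lambda_j:=\lim_{n\to\infty}\deg_j(f^n)^{1/n},\qquad \deg_j(f^n):=\int_X (f^n)^*\omega^j\wedge\omega^{k-j},\qquad 0\le j\le k.$$
The limits exist and the sequence $(\lambda_j)$ is log-concave, see \cite{DS2,DS5}. The {\it topological entropy} $\htop(f)$ is defined by Bowen's formula, using $(n,\epsilon)$-separated sets of points whose orbits avoid $I(f)$. A finite separated set can be moved slightly, so the value does not change if one also removes a countable union of proper subvarieties.

\begin{theorem}[Dinh--Sibony \cite{DS2}]\label{th:upper}
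We have $\htop(f)\le\max_j\log\lambda_j$.
\end{theorem}

The question of equality goes back to Friedland \cite{Friedland}. Guedj \cite{Guedj1} observed that it can fail: the map $(z,w)\mapsto(z^d,w+1)$ has $\lambda_1=\lambda_2=d$ and has zero entropy on $\PP^2$. One says that $f$ is {\it cohomologically hyperbolic of index $s$} if $\lambda_s>\lambda_j$ for all $j\ne s$. As part of a conjectural description of such maps, Guedj proposed a positive answer to the following problem.

\medskip\noindent
{\bf Entropy problem.} Show that $\htop(f)=\log\lambda_s$ when $f$ is cohomologically hyperbolic of index $s$.
\medskip

The case $s=k$ was settled by Guedj \cite{Guedj2}, see also \cite{DS1,DS2}. For $s<k$, the known approach constructs a measure of maximal entropy as an intersection of invariant currents, and it needs further hypotheses.

For birational maps of surfaces, Bedford--Diller \cite{BD} and Dujardin \cite{Dujardin} assume that the orbits of the indeterminacy points of $f$ and $f^{-1}$ do not approach each other too fast. This holds, on a suitable model, for maps defined over a number field (Jonsson--Reschke \cite{JR}). It fails in examples of Favre \cite{Favre} and Buff \cite{Buff}. For non-invertible surface maps, Diller--Dujardin--Guedj \cite{DDG} assume algebraic stability and a finite energy condition. Stability cannot always be achieved, since $\lambda_1$ may be transcendental (Bell--Diller--Jonsson \cite{BDJ}). Diller--Roeder \cite{DR} construct invariant currents for a class of toric maps without stability. In higher dimension, De Th\'elin--Vigny \cite{DTV} treat birational maps of $\PP^k$ under a summability condition. To our knowledge, the problem has remained open even for birational maps of $\PP^2$.

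Here is our main result.

\begin{theorem}\label{th:main}
Let $f$ be a dominant rational self-map of a complex projective manifold $X$ of dimension $k\ge2$. Assume that $f$ is cohomologically hyperbolic of index $s=1$ or $s=k-1$. Then, for every proper subvariety $V$ and every $\epsilon>0$, there is a compact set $\cK\subset X\setminus(V\cup I(f))$ such that
$$f(\cK)\subset\cK\qquad\mbox{and}\qquad \htop(f|_\cK)\ge\log\lambda_s-\epsilon .$$
In particular, $\htop(f)=\log\lambda_s$.
\end{theorem}

\begin{corollary}\label{cor:dim3}
The entropy problem has a positive answer on projective manifolds of dimension at most $3$. Every birational self-map of a projective surface satisfies $\htop(f)=\log\lambda_1$.
\end{corollary}

\begin{corollary}\label{cor:hyp}
Let $f$ be as in Theorem \ref{th:main} and let $\epsilon>0$. There is an ergodic invariant probability measure, with compact support disjoint from $I(f)$ and from the critical set, whose entropy is at least $\log\lambda_s-\epsilon$ and whose Lyapunov exponents satisfy
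$$\chi_1\ge\dots\ge\chi_s\ge\tfrac12\log\frac{\lambda_s}{\lambda_{s-1}}-\epsilon,\qquad
\tfrac12\log\frac{\lambda_{s+1}}{\lambda_s}+\epsilon\ge\chi_{s+1}\ge\dots\ge\chi_k .$$
\end{corollary}

We do not construct a measure of maximal entropy, and we do not treat the indices $2\le s\le k-2$.

\medskip
Let us describe the method for $s=1$ and $X=\PP^k$. The area of the image of a general curve $C$ under $f^n$ is about $\lambda_1^n$. Area can be converted into entropy as long as the orbits remain in a compact set on which $f$ is holomorphic. We therefore fix a hypersurface $Z\supset I(f)$ and a large number $M$. At each step we delete from $C$ the points whose orbit comes within about $e^{-M}$ of $Z$. We have to show that what is left still grows at a rate close to $\lambda_1$.

The tool comes from the work of Dinh and Sibony on meromorphic transforms \cite{DS1}. To integrate a test form on the members of a family of subvarieties, they regard the integral as a function of the parameter. The $\ddc$ of this function is controlled by the intermediate degree of the next order. The exponential integrability of quasi-plurisubharmonic (q.p.s.h.) functions then compares the function with its mean. For a positive $(1,1)$-form $\Phi$ and the translates of $C$ by automorphisms $g$ within distance $r$ of the identity, this gives an estimate of the form
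\begin{equation}\label{eq:idea}
\mathop{\rm mean}_{g}\int_{g(C)}\Phi\ \lesssim\ \Big(\|\Phi\|+\|\ddc\Phi\|\log\frac1r\Big)\deg C .
\end{equation}

We take $\Phi=(f^q)^*(h^2\omega)$, where $h$ is a logarithmic cut-off function, equal to $1$ on the $e^{-M}$-neighbourhood of a hypersurface. Then $\|\ddc\Phi\|$ is of order $\lambda_2^q/M$, and $\|\Phi\|$ tends to $0$ as $M\to\infty$. Along the orbits that have not been deleted, $f^q$ has derivatives at most $e^{O(qM)}$. So a translation of size $r=e^{-O(qM)}$ has no effect on them. The number $M$ cancels in (\ref{eq:idea}). The area lost after $q$ steps is thus of order $q\lambda_2^q$, which is small compared with $\lambda_1^q$.

The truncated curves have a boundary, and (\ref{eq:idea}) must be extended to them. We measure the boundary by the Dirichlet integral of the truncating function. The use of such first-order norms, and of regularization by automorphisms with a logarithmic loss, is inspired by \cite{DS3,DS4}. The lower bound for the growth relies on a relation between three consecutive iterates, of the kind introduced by Xie \cite{Xie} and Matsuzawa--Wang \cite{MW}.

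\medskip
Section 2 contains the estimates on q.p.s.h.\ functions. Section 3 introduces the spaces of orbits and the relation between iterates. The estimate of the area near a hypersurface is proved in Section 4 and the growth of truncated curves in Section 5. The main results are deduced in Section 6. An appendix proves the case of Yomdin's theorem that we need.

\medskip
Throughout, $k\ge2$, $\cL$ is a very ample line bundle on $X$, and $\omega$ is the curvature form of a positive metric on $\cL$. We normalize $\ddc=\frac i\pi\partial\bar\partial$. The Fubini--Study form $\FS$ has mass $1$, and $\|S\|$ is the mass of a positive current $S$. Positive forms are allowed to be degenerate. The letter $c$ denotes positive constants which may change from line to line.

\section{Preliminaries}

In this section we recall the estimate of \cite{DS1} on which the proof rests. We then apply it to curves carrying a weight.

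\Sub{2.1}{Functions with controlled $\ddc$}

Let $(W,\omega_W)$ be a compact K\"ahler manifold, with volume normalized to $1$. We use the following facts from \cite[Propositions 2.1, 2.2 and A.3]{DS1}. A positive closed $(1,1)$-current of mass $1$ can be written $\alpha+\ddc v$, with $\alpha$ smooth, $-c\,\omega_W\le\alpha\le c\,\omega_W$, and $v$ q.p.s.h.\ of mean $0$. The q.p.s.h.\ functions $v$ of mean $0$ with $\ddc v\ge-c\,\omega_W$ are uniformly bounded from above. For some $a>0$, the integrals $\int e^{-av}$ of these functions are uniformly bounded.

\begin{lemma}\label{lem:DS}
Let $\vartheta\in L^1(W)$ satisfy $\ddc\vartheta\ge-S$, where $S$ is a positive closed $(1,1)$-current. Let $\nu$ be a probability measure with density at most $e^L$, $L\ge1$. Then
$$\int\vartheta\,d\nu\le\int\vartheta\,d{\rm vol}+cL\|S\|,$$
where $c$ depends only on $(W,\omega_W)$.
\end{lemma}

\begin{proof}
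If $S=0$, then $\vartheta$ is constant. Otherwise we can assume $\|S\|=1$ and write $S=\alpha+\ddc v$ as above. Since $\ddc(\vartheta+v)\ge-c\,\omega_W$, we have $\vartheta+v\le\int\vartheta\,d{\rm vol}+c$ almost everywhere. By Jensen's inequality,
$-a\int v\,d\nu\le\log\int e^{-av}d\nu\le L+c$.
\end{proof}

\Sub{2.2}{Weighted curves}

A {\it weighted curve} in $\PP^k$ is a triple $(C,\gamma,\chi)$. Here $C$ is a compact Riemann surface, possibly disconnected, $\gamma:C\to\PP^k$ is holomorphic, and $\chi:C\to[0,1]$ is smooth. Its {\it area} and its {\it energy} are
$$A:=\int_C\chi^2\gamma^*\FS,\qquad D:=\int_Cd\chi\wedge\dc\chi .$$
Weighted curves in $X$ are defined in the same way, with $\omega$ in place of $\FS$.

\begin{lemma}\label{lem:CLN}
Let $w$ be a smooth function on $\PP^k$ with $0\le w\le L$ and $\ddc w\ge-\FS$. Then
$\int\chi^2\gamma^*(\FS+\ddc w)\le3A+5LD$.
\end{lemma}

\begin{proof}
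Write $w$ for $w\circ\gamma$ and put $J:=\int\chi^2dw\wedge\dc w$. By Stokes' formula and the Cauchy--Schwarz inequality,
$$J=-\int\chi^2w\,\ddc w-2\int\chi w\,d\chi\wedge\dc w\le LA+2L\sqrt{DJ}.$$
So $J\le2LA+4L^2D$, and $\int\chi^2\ddc w\le2\sqrt{DJ}\le LD+J/L\le2A+5LD$.
\end{proof}

Fix a probability measure with smooth density on the complex matrices of size $k+1$. We take it supported in the unit ball of the operator norm and invariant under multiplication by $e^{i\theta}$. Let $g'$ and $g_1$ be independent random matrices with this law. For $0<r\le1/4$ put
$$L:=\log(1/r),\qquad g_0:=I+rg'.$$
Invertible matrices act on $\PP^k$, and $\EE$ denotes expectation. For a unit vector $x$, the law of $g_1x$ has a density bounded by $c$, and that of $g_0x$ has a density bounded by $cr^{-2k-2}$.

\begin{lemma}\label{lem:reg}
Let $S$ be a positive closed $(1,1)$-current on $\PP^k$. The smooth form $S_r:=\EE\,g_0^*S$ satisfies
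$$\int\chi^2\gamma^*S_r\le c\,\|S\|\,(A+LD)$$
for every weighted curve, with $c$ depending only on $k$.
\end{lemma}

\begin{proof}
Assume $\|S\|=1$ and write $S=\FS+\ddc v$ with $\max v=0$. Apply Lemma \ref{lem:DS} to $-v$ and to the law of $g_0x$. It shows that $v_r:=\EE\,v\circ g_0$ takes its values in $[-cL,0]$. We also have $\EE\,g_0^*\FS\le c\,\FS$. Hence $0\le S_r\le c(\FS+\ddc w)$, where $w:=L+v_r/c$ satisfies the hypotheses of Lemma \ref{lem:CLN}.
\end{proof}

\section{Orbits and intermediate degrees}

In this section $f$ is as in Theorem \ref{th:main}. We treat the two indices together by following orbits forward in one case and backward in the other.

\Sub{3.1}{Spaces of orbits}

If $s=1$, put $F:=f$ and $b:=1$. Otherwise, let $F$ be the correspondence $f^{-1}$ and put $b:=\lambda_k$. So a general point has $b$ images under $F$.

For each $n$, choose a projective manifold $Y_n$ and a birational morphism $\nu:Y_n\to X$ such that the maps $f^i\circ\nu$, $i\le n$, are morphisms. We take $Y_0=X$. Put $x_i:=f^i\circ\nu$ in the first case and $x_i:=f^{n-i}\circ\nu$ in the second. A general point of $Y_n$ is identified with the $F$-orbit $(x_0,\dots,x_n)$, and the map $x_0$ has degree $b^n$. Write $\omega_i:=x_i^*\omega$ and $\cL_i:=x_i^*\cL$, and define
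$$d_j(n):=b^{-n}\int_{Y_n}\omega_n^j\wedge\omega_0^{k-j},\qquad \ell_j:=\lim_{n\to\infty}d_j(n)^{1/n}.$$
We have $\ell_j=\lambda_j$ in the first case and $\ell_j=\lambda_{k-j}/\lambda_k$ in the second. The hypothesis and log-concavity give
\begin{equation}\label{eq:ell}
b\,\ell_1=\lambda_s,\qquad \ell_1>\max(1,\ell_2),\qquad \ell_1\ge\ell_2\ge\dots\ge\ell_k .
\end{equation}

\Sub{3.2}{A relation between three iterates}

Let $K\ge10^4$ be an integer. We say that $f$ satisfies $({\rm H}_K)$ if
\begin{enumerate}
\item[(H1)] the line bundle $\cL_2+K\cL_0-K\cL_1$ is big on $Y_2$;
\item[(H2)] $K/20>\max(1,\ell_2)$;
\item[(H3)] $d_1(1)\ge(K/20)\,d_1(0)$.
\end{enumerate}
Statements of the type (H1) are proved in \cite{MW,Xie}. We give the argument since we also need it for $f^{-1}$.

\begin{proposition}\label{prop:big}
Let $\max(1,\ell_2)<\kappa<\ell_1$. For $n$ large, $f^n$ satisfies $({\rm H}_K)$ with $K:=\lfloor\kappa^n\rfloor$.
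\end{proposition}

\begin{proof}
Passing to $f^n$ replaces $b$ and $\ell_j$ by their $n$-th powers. So (H2) and (H3) hold for $n$ large.

For (H1) we use two known results. The first is Siu's criterion \cite[Theorem 2.2.15]{Laz}: if $P$ and $Q$ are nef and $P^k>kP^{k-1}\cdot Q$, then $P-Q$ is big. The second is the inequality
$$\|(f^n)^*S\|\le c\,\|S\|\deg_j(f^n).$$
It holds for positive closed $(j,j)$-currents $S$, the pull-back being taken on a Zariski open set, with $c$ depending only on $(X,\omega)$; see \cite{DS2} and \cite[Lemma 2.8 and Proposition 3.1]{DS1}.

Apply this inequality to $S=(f^n)^*\omega^j\wedge\omega$ when $F=f$, and to $S=(f^n)^*\omega^{k-1-j}\wedge\omega$ when $F=f^{-1}$. In both cases we get, for $0\le j\le k-1$,
$$I_j:=b^{-2n}\int_{Y_{2n}}\omega_{2n}^j\wedge\omega_n\wedge\omega_0^{k-1-j}\le c\,d_j(n)\,d_{j+1}(n).$$
Take $P:=\cL_{2n}+K\cL_0$ and $Q:=K\cL_n$ on $Y_{2n}$. Since $P^k\ge kK^{k-1}b^{2n}d_1(2n)$, it is enough to check that
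$$d_1(2n)>\sum_{j=0}^{k-1}\binom{k-1}{j}K^{1-j}I_j .$$
The left side has exponential rate $\ell_1^2$. By (\ref{eq:ell}), the term $j=0$ has rate at most $\kappa\ell_1$, and the other terms have rate at most $\ell_1\ell_2$. So the inequality holds for $n$ large.
\end{proof}

\Sub{3.3}{Local branches}

Fix a finite morphism $\pi:X\to\PP^k$. A non-empty hypersurface $Z\subset X$ is {\it admissible} if it contains $I(f)$ and the ramification locus of $\pi$, and if, over $X\setminus Z$, the map $x_0:Y_1\to X$ is an unramified covering on which $(x_0,x_1)$ is injective. Every proper subvariety lies in an admissible hypersurface.

Fix such a $Z$. Near a point of $X\setminus Z$, the correspondence $F$ consists of $b$ holomorphic branches with distinct values. From now on, an {\it orbit of length $q$} is a sequence $(x_0,\dots,x_q)$ with $x_i\notin Z$ and $x_{i+1}\in F(x_i)$ for $i<q$.

\begin{lemma}\label{lem:branch}
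Let $a\ge1$. There is $c_1>0$ such that the following holds for all $q\ge1$ and all large $M$, with $\rho:=e^{-c_1qM}$. An orbit of length $q$ with $\dist(x_i,Z)\ge e^{-aM}$ for $i<q$ extends to a holomorphic family of orbits $(\xi_0(w),\dots,\xi_q(w))$, parametrized by the ball $B(\pi(x_0),\rho)$, such that
$$\pi(\xi_0(w))=w,\qquad \dist(\xi_i(w),x_i)\le\tfrac12e^{-aM}\quad(0\le i\le q).$$
Two distinct orbits with the same $x_0$ give families which differ at every $w$.
\end{lemma}

\begin{proof}
The Jacobians of $x_0:Y_1\to X$ and of $\pi$ vanish only over $Z$. By \L ojasiewicz's inequality, they are at least $e^{-cM}$ over the points at distance at least $e^{-aM}$ from $Z$. At such a point, the inverse function theorem shows that the branches of $F$ and the local inverse of $\pi$ are defined on balls of radius $e^{-cM}$, with derivatives at most $e^{cM}$. We compose $q+1$ of these maps. The last assertion holds because distinct branches take distinct values.
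\end{proof}

\section{Area near a hypersurface}

In this section we prove (\ref{eq:idea}) for weighted curves, first in an abstract setting. We then apply it to the iterates of $F$.

\Sub{4.1}{An abstract estimate}

Let $Y$ be a projective manifold of dimension $k$ and $p:Y\to\PP^k$ a surjective morphism. Let $\Omega$ and $\Sigma$ be smooth positive closed $(1,1)$-forms on $Y$. Let $h$ be a smooth real function on $Y$ such that
\begin{equation}\label{eq:Sigma}
dh\wedge\dc h\le\Sigma\qquad\mbox{and}\qquad\ddc(h^2)\ge-\Sigma .
\end{equation}
Put
$$\Phi:=p_*(h^2\Omega),\qquad m:=\|\Phi\|,\qquad\delta:=\int_Y\Sigma\wedge\Omega\wedge p^*\FS^{k-2}.$$
The form $\Phi$ is positive with $L^1$ coefficients. The number $\delta$ plays the role of the intermediate degree in \cite{DS1}. We keep the notation $r,L,g_0,g_1$ of Section 2.2.

\begin{theorem}\label{th:abstract}
Let $g:=(I+rg_1)g_0$, so that $\|g-I\|\le3r$. Every weighted curve $(C,\gamma,\chi)$ in $\PP^k$ satisfies
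$$\EE\int_C\chi^2(g\circ\gamma)^*\Phi\le c\,(m+L\delta)(A+LD),$$
where $c$ depends only on $k$.
\end{theorem}

We join $g$ to an automorphism which is far from the identity. For $t\in\CC$ with $|t|<2/3$, put $g^t:=(I+tg_1)g_0$, and consider
$$\cW:=\big\{(z,t,g_0,g_1,y):\ z\in C,\ y\in Y,\ g^t(\gamma(z))=p(y)\big\}.$$
Here $g_0$ and $g_1$ run over small neighbourhoods of the supports of their laws. The map $g_0\mapsto g^t(\gamma(z))$ is a submersion. So $\cW$ is a manifold and $t:\cW\to\CC$ is a submersion. The projection which forgets $y$ is proper and generically finite.

Let $\mu$ be the law of $(g_0,g_1)$, viewed as a smooth form of top degree in these variables. All forms below are pulled back to $\cW$.

\begin{lemma}\label{lem:two}
We have
\begin{enumerate}
\item[{\rm(a)}] $\displaystyle\int_\cW h^2\,d\chi\wedge\dc\chi\wedge\Omega\wedge\mu\le c\,(m+L\delta)\,D$;
\item[{\rm(b)}] $\displaystyle\int_\cW\chi^2\,\Sigma\wedge\Omega\wedge\mu\le c\,\delta\,(A+LD)$.
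\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $G$ be the Grassmannian of lines in $\PP^k$. For almost every $l\in G$ put
$$\vartheta(l):=\int_{p^{-1}(l)}h^2\Omega .$$
This function is the direct image of $h^2\Omega$ by the projection of the manifold $\{(y,l):p(y)\in l\}$ to $G$. By (\ref{eq:Sigma}), $\ddc\vartheta\ge-S$, where $S$ is the direct image of $\Sigma\wedge\Omega$. By unitary invariance, the mean of $\vartheta$ is $m$ and $\|S\|=c\delta$.

Fix $z$, and let $x$ be a unit vector representing $\gamma(z)$. The map $t\mapsto g^t(\gamma(z))$ is, almost surely, an injective parametrization of part of the line $l_z$ spanned by $g_0x$ and $g_1g_0x$. This pair of vectors is bounded and its law has density at most $cr^{-2k-2}$. So its law is at most $cr^{-2k-2}$ times a Gaussian law. Hence $l_z$ has density at most $cr^{-2k-2}$ on $G$, and Lemma \ref{lem:DS} gives $\EE\,\vartheta(l_z)\le c(m+L\delta)$.

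The form $d\chi\wedge\dc\chi\wedge\mu$ has top degree in $(z,g_0,g_1)$. So the integral in (a) is at most $\int_C\EE\,\vartheta(l_z)\,d\chi\wedge\dc\chi$, and (a) follows.

\smallskip
(b) Fix $g_1$ and consider the dominant rational map
$$\xi:Y\times\PP^1\dashrightarrow\PP^k,\qquad \xi(y,t):=(I+tg_1)^{-1}p(y).$$
Resolve its indeterminacies and put $S^{g_1}:=\xi_*(\Sigma\wedge\Omega)$. This is a positive closed $(1,1)$-current with $L^1$ coefficients, obtained by integration along the fibres of $\xi$.

Let $H$ be the class of a point of $\PP^1$ and put $P:=p^*{\cal O}(1)+kH$. By Cramer's rule, $\xi$ is given by sections of $P$. So $P-\xi^*{\cal O}(1)$ is effective on the resolution. The classes of $\Sigma$, $\Omega$, $P$ and $\xi^*{\cal O}(1)$ are nef, hence
$$\|S^{g_1}\|=\Sigma\cdot\Omega\cdot\xi^*{\cal O}(1)^{k-1}\le\Sigma\cdot\Omega\cdot P^{k-1}=k(k-1)\delta .$$

The equation of $\cW$ reads $\xi(y,t)=g_0(\gamma(z))$. Integrate first in $(t,y)$ and then in $g_0$. By positivity, the integral in (b) is at most $\EE\int_C\chi^2\gamma^*(S^{g_1})_r$. We conclude with Lemma \ref{lem:reg}.
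\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:abstract}]
Put $\eta:=\chi(z)h(y)$ and
$$\varphi(t):=\EE\int_C\chi^2(g^t\circ\gamma)^*\Phi .$$
Then $\varphi=t_*(\eta^2\Omega\wedge\mu)$. This function is smooth. It is radial, because the law of $g_1$ is invariant under rotation. We want to bound $\varphi(r)$.

First let $t=1/2$. The matrices $g^{1/2}$ lie in a fixed compact set of invertible matrices. For each $x\in\PP^k$, the point $g^{1/2}(x)$ has density at most $c$. Therefore $\EE\,(g^{1/2})^*\Phi\le c\,m\,\FS$, and
$$\varphi(1/2)\le c\,mA .$$

Next, the form $\Omega\wedge\mu$ is closed and positive, of bidimension $(1,1)$. So $d\varphi=2t_*(\eta\,d\eta\wedge\Omega\wedge\mu)$. The Cauchy--Schwarz inequality on the fibres of $t$, applied to $d\eta$ and $\eta\,dt$, gives
$$d\varphi\wedge\dc\varphi\le4\varphi\cdot t_*(d\eta\wedge\dc\eta\wedge\Omega\wedge\mu).$$
It follows that
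$$\int_r^{1/2}\Big(\frac{d\sqrt\varphi}{dt}\Big)^2t\,dt\le{\cal E}:=\int_\cW d\eta\wedge\dc\eta\wedge\Omega\wedge\mu .$$
(If $\varphi$ has zeros, add a small positive constant to it.) A second use of the Cauchy--Schwarz inequality yields
$$\varphi(r)\le2\varphi(1/2)+2L{\cal E}.$$
By (\ref{eq:Sigma}), $d\eta\wedge\dc\eta\le2h^2d\chi\wedge\dc\chi+2\chi^2\Sigma$. So Lemma \ref{lem:two} gives
$${\cal E}\le c(m+L\delta)D+c\delta(A+LD),$$
and the theorem follows.
\end{proof}

\Sub{4.2}{Application to the iterates}

Let $Z$ be admissible and let $a\ge1$. Let $u:=\log\|\sigma_1\|\le0$, where $\sigma_1$ is a non-zero section of $N_1\cL$ for some $N_1\ge1$. We call an orbit of length $q$ {\it deep} if
$$\dist(x_i,Z)\ge e^{-aM}\ \mbox{ for } i<q,\qquad\mbox{and}\qquad u(x_q)<-M .$$
Given a weighted curve $(C,\gamma,\chi)$ in $X$, consider the pairs formed by a point $z\in C$ and an orbit of length $q$ starting at $\gamma(z)$. They form a Riemann surface, on which $\chi$ and $\omega_q$ are defined.

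\begin{proposition}\label{prop:deep}
There is $c>0$, independent of $q$, such that for each $q\ge1$ and all $M\ge M_0(q)$, every weighted curve in $X$ satisfies
$$b^{-q}\int_{\rm deep}\chi^2\omega_q\le\epsilon_q\,(A+MD),\qquad\epsilon_q:=c\,q^2\,(1+d_2(q)).$$
\end{proposition}

\begin{proof}
We apply Theorem \ref{th:abstract} with $Y:=Y_q$, $p:=\pi\circ x_0$ and $\Omega:=b^{-q}\omega_q$.

Let $h_0:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1/2]$ and to $0$ on $[-1/4,\infty)$. Put $h:=h_0(u(x_q)/M)$. Choose a smooth convex function $\tau$, constant near $-\infty$, with $0\le\tau'\le1$ and $\tau''>0$ on $[-1/2,-1/4]$. Outside the poles of $u$ we have $\ddc u=-N_1\omega$. So the smooth closed form $\beta:=2N_1\omega+M\ddc\tau(u/M)$ satisfies
$$\beta\ge N_1\omega+M^{-1}\tau''(u/M)\,du\wedge\dc u .$$
Hence (\ref{eq:Sigma}) holds with $\Sigma:=cM^{-1}x_q^*\beta$, for a constant $c$ independent of $q$ and $M$. The class of $\beta$ is that of $2N_1\omega$. Therefore
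$$\delta\le c\,d_2(q)/M .$$
For fixed $q$, the support of $h$ shrinks to a hypersurface as $M\to\infty$. So $m\le1$ for $M$ large.

Let $\rho$ be as in Lemma \ref{lem:branch} and take $r:=\rho^3$. Then $L=3c_1qM$. Theorem \ref{th:abstract}, applied to $(C,\pi\circ\gamma,\chi)$, gives
\begin{equation}\label{eq:avg}
\EE\int_C\chi^2(g\circ\pi\circ\gamma)^*\Phi\le c\,(1+q\,d_2(q))\,(A+qMD).
\end{equation}

It remains to remove the perturbation $g$. Consider a deep orbit and the family $(\xi_0,\dots,\xi_q)$ of Lemma \ref{lem:branch}. Put $w:=\pi(x_0)$. In a chart around $x_q$, Cauchy's estimates bound the first two derivatives of $\xi_q$ by $c\rho^{-1}$ and $c\rho^{-2}$ on $B(w,\rho/2)$. Since $\|g-I\|\le3\rho^3$, the values of $\xi_q\circ g$ and $\xi_q$ at $w$ differ by at most $c\rho^2$, and their differentials differ by at most $c\rho$.

The function $e^u$ is Lipschitz, and we may assume $c_1\ge1$. So for $M$ large we have $u(\xi_q(gw))\le-M/2$. Thus $h=1$ on the perturbed orbit. We also have, at the point $w$,
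$$\xi_q^*\omega\le c\,g^*\xi_q^*\omega+c\,\FS .$$

There are at most $b^q$ deep orbits starting at $x_0$. For almost every $g$, their perturbations are distinct points of the fibre $p^{-1}(gw)$. Summing over these orbits, we obtain at $w$
$$b^{-q}\sum\xi_q^*\omega\le c\,g^*\Phi+c\,\FS .$$
Take the expectation, pull back by $\pi\circ\gamma$, and integrate against $\chi^2$. The proposition follows from (\ref{eq:avg}).
\end{proof}

\section{Growth of truncated curves}

In this section we show that a general curve keeps most of its growth rate when its orbits are confined to a large compact subset of $X\setminus Z$.

\begin{theorem}\label{th:growth}
Assume that $f$ satisfies $({\rm H}_K)$, and let $Z$ be admissible. There are a smooth curve $C\subset X$, a compact set $\cK_0\subset X\setminus Z$ and $c>0$ with the following property. For $N\ge2$, let $G_N$ be the set of orbits of length $N$ with $x_0\in C$ and $x_0,\dots,x_{N-1}\in\cK_0$. Then
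$$\int_{G_N}\omega_N\ge c\,(bK/20)^N .$$
\end{theorem}

We first define the truncation. Let $\sigma_0$ be a non-zero section of a multiple of $\cL$ vanishing on $Z$. By (H1) and Kodaira's lemma, some multiple $N_0(\cL_2+K\cL_0-K\cL_1)$ has a non-zero section $\sigma$ divisible by $x_0^*\sigma_0\cdot x_1^*\sigma_0$. Normalize it so that $\psi:=N_0^{-1}\log\|\sigma\|\le0$. Outside the poles of $\psi$ we have
\begin{equation}\label{eq:psi}
\ddc\psi=K\omega_1-\omega_2-K\omega_0 .
\end{equation}
The divisibility gives a constant $a\ge1$ such that, for all $M\ge1$,
\begin{equation}\label{eq:far}
\psi>-2M\quad\Longrightarrow\quad\dist(x_i,Z)\ge e^{-aM}\ \mbox{ for } i=0,1 .
\end{equation}

The images of $\{\sigma=0\}$ under $x_1$ and $x_2$ are proper subvarieties of $X$. Taking a power of a section which vanishes on them, we find a section $\sigma_1$ of a multiple of $\cL$ such that $\sigma$ divides $x_1^*\sigma_1$ and $x_2^*\sigma_1$. After scaling, $u:=\log\|\sigma_1\|$ satisfies
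\begin{equation}\label{eq:u}
u(x_1)\le\psi,\qquad u(x_2)\le\psi\qquad\mbox{on } Y_2 .
\end{equation}

Let $C$ be the intersection of $k-1$ very general members of $|\cL|$. By Bertini's theorem, the curves $C_n:=x_0^{-1}(C)\subset Y_n$ are smooth. We can ask that they meet each of countably many given proper subvarieties in a finite set. So, up to a finite set, $C_n$ is the set of orbits of length $n$ starting on $C$. The map $C_{n+1}\to C_n$ which forgets the last point is holomorphic of degree $b$. The function
$$\psi_n:=\psi(x_n,x_{n+1},x_{n+2})$$
is defined on $C_{n+2}$ and has finitely many poles.

In the rest of this section, $\int$ stands for $b^{-n}\int_{C_n}$. This does not depend on $n$ once the integrand is defined on $C_n$.

Fix a smooth non-decreasing function $\theta$ with $\theta=0$ on $(-\infty,-2]$, $\theta=1$ on $[-1,\infty)$, and $\theta'\le2$. Put
$$\chi_{-2}=\chi_{-1}:=1,\qquad\chi_n:=\chi_{n-1}\,\theta(\psi_n/M)\quad(n\ge0).$$
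These functions are smooth. Put $a_{-2}:=\int\omega_0$, $a_{-1}:=\int\omega_1$, $D_{-1}:=0$ and, for $n\ge0$,
$$a_n:=\int_{\psi_n>-2M}\chi_{n-1}^2\,\omega_{n+2},\qquad a_n':=\int\chi_n^2\,\omega_{n+1},\qquad D_n:=M\int d\chi_n\wedge\dc\chi_n .$$
Observe that $\int\chi_n^2\omega_{n+2}\le a_n$ for all $n\ge-2$.

\begin{lemma}\label{lem:rec}
For $n\ge0$, put $E_n:=a_n+Ka_{n-2}$. Then
$$D_n\le130D_{n-1}+32E_n\qquad\mbox{and}\qquad Ka_n'\le5E_n+17D_{n-1}.$$
\end{lemma}

\begin{proof}
Put $v:=\max(\psi_n+2M,0)$ and $J:=M^{-1}\int\chi_{n-1}^2\,dv\wedge\dc v$. The function $v$ is Lipschitz, takes its values in $[0,2M]$, and vanishes near the poles of $\psi_n$. By (\ref{eq:psi}), $-\ddc\psi_n\le\omega_{n+2}+K\omega_n$ on the support of $v$. Stokes' formula gives
$$MJ=-\int\chi_{n-1}^2v\,\ddc\psi_n-2\int\chi_{n-1}v\,d\chi_{n-1}\wedge\dc v\le2ME_n+4M\sqrt{D_{n-1}J}.$$
Hence
\begin{equation}\label{eq:J}
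J\le4E_n+16D_{n-1}.
\end{equation}
We have $d\chi_n=\theta\,d\chi_{n-1}+M^{-1}\chi_{n-1}\theta'\,dv$, where $\theta$ and $\theta'$ are evaluated at $\psi_n/M$. So $D_n\le2D_{n-1}+8J$, and the first inequality follows.

For the second one, we use Stokes' formula again:
$$\int\chi_n^2\,\ddc\psi_n=-2\int\theta^2\chi_{n-1}\,d\chi_{n-1}\wedge\dc v-\frac2M\int\chi_{n-1}^2\,\theta\theta'\,dv\wedge\dc v .$$
The last term is non-positive. So the left side is at most $2\sqrt{D_{n-1}J}\le D_{n-1}+J$. By (\ref{eq:psi}), it is at least $Ka_n'-E_n$. We conclude with (\ref{eq:J}).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:growth}]
Put $\Lambda:=K/20$. Let $\epsilon_q$ be given by Proposition \ref{prop:deep} for our $Z$, $a$ and $u$. By (H2), we can fix $q\ge1$ such that
$$101\,\epsilon_q\Lambda^{-q}\le1/2 .$$
Then fix $M\ge M_0(q)$ so large that
\begin{equation}\label{eq:init}
\int_{u(x_{n+1})<-M}\omega_{n+1}\le\tfrac12a_{-1}\qquad\mbox{for } 0\le n\le q .
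\end{equation}
We prove by induction on $n\ge-1$ that
\begin{equation}\label{eq:ind}
a_n\ge\Lambda a_{n-1}\qquad\mbox{and}\qquad D_n\le100a_n .
\end{equation}
For $n=-1$ this is (H3), since $a_{-2}=d_1(0)$ and $a_{-1}=d_1(1)$. Let $n\ge0$ and assume (\ref{eq:ind}) up to rank $n-1$.

We claim that $a_n'\ge a_{n-1}/2$. By (\ref{eq:u}), where $u(x_{n+1})\ge-M$ we have $\psi_n\ge-M$, and also $\psi_{n-1}\ge-M$ if $n\ge1$. So $\chi_n=\chi_{n-2}$ there. Hence $a_n'\ge a_{n-1}-R_n$, where
$$R_n:=\int_{\psi_{n-1}>-2M,\ u(x_{n+1})<-M}\chi_{n-2}^2\,\omega_{n+1}.$$
The condition on $\psi_{n-1}$ is omitted when $n=0$. If $n\le q$, then (\ref{eq:init}) gives $R_n\le a_{-1}/2\le a_{n-1}/2$.

Suppose $n>q$ and put $j:=n-1-q$. On the part of the domain of integration where $\chi_{n-2}>0$, we have $\psi_i>-2M$ for all $i\le n-1$. By (\ref{eq:far}), the orbit $(x_{j+2},\dots,x_{n+1})$, of length $q$, is deep. Moreover $\chi_{n-2}\le\chi_j$. Apply Proposition \ref{prop:deep} to the weighted curve $(C_{j+2},x_{j+2},\chi_j)$ and divide by $b^{j+2}$. We get
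$$R_n\le\epsilon_q(a_j+D_j)\le101\,\epsilon_q\,a_j\le101\,\epsilon_q\Lambda^{-q}a_{n-1}\le a_{n-1}/2 .$$
The claim is proved.

By induction, $Ka_{n-2}\le20a_{n-1}$ and $D_{n-1}\le100a_{n-1}$. The second inequality of Lemma \ref{lem:rec} gives
$$Ka_{n-1}/2\le5a_n+1800a_{n-1}.$$
Since $K\ge10^4$, it follows that $a_n\ge\Lambda a_{n-1}$. The first inequality of the lemma then gives
$$D_n\le32a_n+13640a_{n-1}\le100a_n .$$
This proves (\ref{eq:ind}).

Take $\cK_0:=\{\dist(\cdot,Z)\ge e^{-aM}\}$. By (\ref{eq:far}), the integrand of $a_{N-2}$ is carried by $G_N$, up to a finite set. So the integral of $\omega_N$ on $G_N$, without normalization, is at least $b^Na_{N-2}\ge b^N\Lambda^{N-1}a_{-1}$.
\end{proof}

\section{Entropy}

In this section we convert the growth of area into separated orbits and prove the results of the introduction.

\begin{proposition}\label{prop:entropy}
Assume that $f$ satisfies $({\rm H}_K)$, and let $V$ be a proper subvariety. There is a compact set $\cK\subset X\setminus(V\cup I(f))$ with $f(\cK)\subset\cK$ and $\htop(f|_\cK)\ge\log(bK/20)$.
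\end{proposition}

\begin{proof}
Choose an admissible $Z$ containing $V$, and let $C$, $\cK_0$, $G_N$ be as in Theorem \ref{th:growth}. Fix $\eta>0$, and let $\epsilon>0$ be given by Proposition \ref{prop:Yomdin}.

Take a maximal $\epsilon$-separated subset of $G_N$ for the distance $\max_{i\le N}\dist(x_i,x_i')$. The closed balls of radius $\epsilon$ around its points cover $G_N$. So it has at least $c\,(bK/20)^Ne^{-\eta N}$ elements. At the cost of a factor independent of $N$, we can assume that their last coordinates lie in a set of diameter less than $\epsilon$. The sequences $(x_0,\dots,x_{N-1})$ are then $\epsilon$-separated. They lie in $\cK_0$ and are orbits of $f$, read backward when $F=f^{-1}$.

The map $f$ is holomorphic near $\cK_0$. So the sets
$$\cK_T:=\{x:\ f^i(x)\in\cK_0\mbox{ for }0\le i<T\}$$
are compact. They are non-empty and decrease to a compact set $\cK$ with $f(\cK)\subset\cK$.

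Fix $j\ge1$. Let $r_j$ be the least number of open Bowen balls of length $j$ and radius $\epsilon/2$, centred in $\cK$, which cover $\cK$. These balls also cover $\cK_T$ for some $T\ge j$. If $x\in\cK_N$, then $f^{ij}(x)\in\cK_T$ whenever $ij\le N-T$. So an $(N,\epsilon)$-separated subset of $\cK_N$ has at most $c\,r_j^{N/j}$ elements, with $c$ independent of $N$. Therefore
$$\log(bK/20)-\eta\le j^{-1}\log r_j .$$
Letting $j\to\infty$, we get $\htop(f|_\cK)\ge\log(bK/20)-\eta$. The set $\cK$ does not depend on $\eta$, which is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By (\ref{eq:ell}), we can choose $\kappa$ as in Proposition \ref{prop:big} with $\log(b\kappa)>\log\lambda_s-\epsilon$. Take $n$ so large that $f^n$ satisfies $({\rm H}_K)$ with $K=\lfloor\kappa^n\rfloor$, and that
$$n^{-1}\log(b^nK/20)\ge\log\lambda_s-\epsilon .$$
The points $x$ such that $x,f(x),\dots,f^{n-1}(x)$ avoid $V\cup I(f)$ form the complement of a proper subvariety $V'$. Proposition \ref{prop:entropy}, applied to $f^n$ and $V'$, gives a compact set $\cK'$.

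The set $\cK:=\bigcup_{i<n}f^i(\cK')$ is compact, avoids $V\cup I(f)$, and satisfies $f(\cK)\subset\cK$. Its entropy is at least $n^{-1}\htop(f^n|_{\cK'})\ge\log\lambda_s-\epsilon$. The last assertion of the theorem follows from Theorem \ref{th:upper}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim3}]
The index $s$ is at least $1$. If $k\le3$, it is therefore $1$, $k-1$ or $k$. For $s=k$, Guedj \cite{Guedj2} constructed an invariant measure of entropy $\log\lambda_k$ which gives no mass to proper subvarieties. The other cases are covered by Theorem \ref{th:main}. For a birational surface map, $\lambda_0=\lambda_2=1$. So Theorem \ref{th:main} applies if $\lambda_1>1$, and Theorem \ref{th:upper} applies if $\lambda_1=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
We can assume that $\epsilon$ is small. Apply Theorem \ref{th:main} with $\epsilon/2$ and with $V$ containing the critical set. The variational principle gives an ergodic measure on $\cK$ with entropy $h\ge\log\lambda_s-\epsilon$.

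We use the following theorem of De Th\'elin \cite{DT}. Consider an ergodic invariant measure for which the logarithm of the distance to the indeterminacy and critical sets is integrable. If its entropy $h$ exceeds $\log\max(\lambda_{s-1},\lambda_{s+1})$, then
$$\chi_s\ge\tfrac12(h-\log\lambda_{s-1})\qquad\mbox{and}\qquad\chi_{s+1}\le\tfrac12(\log\lambda_{s+1}-h).$$
These hypotheses hold for our measure, and the corollary follows.
\end{proof}

\begin{remarks}\rm
Under the hypotheses of Theorem \ref{th:main}, the entropy does not depend on the birational model, since the dynamical degrees do not \cite{DS2}. The example quoted in the introduction shows that the strict inequality $\lambda_1>\lambda_2$ cannot be dropped when $s=1$.

The compact sets that we obtain depend on $\epsilon$. We have no control, uniform in $\epsilon$, of the entropy at small scales. So the argument does not show that a limit of the measures of Corollary \ref{cor:hyp} has entropy $\log\lambda_s$.
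\end{remarks}

\appendix
\section{Appendix: area in a dynamical ball}

For a smooth map, the following statement is a special case of Yomdin's theorem \cite{Yomdin}. We need it for compositions of local branches of $F$. For holomorphic curves it has a short direct proof.

\begin{proposition}\label{prop:Yomdin}
Let $Z$ be admissible, $\cK_0\subset X\setminus Z$ compact, and $C\subset X$ a smooth compact curve. For every $\eta>0$ there are $\epsilon>0$ and $c>0$ with the following property. Let $(y_0,\dots,y_N)$ be an orbit with $y_0,\dots,y_{N-1}\in\cK_0$. Let $B$ be the set of orbits $(x_0,\dots,x_N)$ with $x_0\in C$ and $\dist(x_i,y_i)\le\epsilon$ for all $i$. Then $\int_B\omega_N\le c\,e^{\eta N}$.
\end{proposition}

\begin{lemma}\label{lem:cond}
Let $U$ be a Riemann surface and $\phi:U\to[0,1)$ a proper continuous subharmonic function, with $\ddc\phi$ of finite mass. If $w$ is subharmonic on $U$ and $0\le w\le Q$, then
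$$\int_{\phi<1/2}\ddc w\le4Q\int_U\ddc\phi .$$
\end{lemma}

\begin{proof}
The subharmonic function $\max(w,4Q(\phi-1/2))$ equals $w$ on $\{\phi<1/2\}$. It equals $4Q(\phi-1/2)$ outside the compact set $\{\phi\le3/4\}$. By Stokes' formula, its $\ddc$ has total mass $4Q\int_U\ddc\phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Yomdin}]
Choose holomorphic charts $\zeta_y$, centred at the points $y\in X$, on balls of a fixed radius. We take them bi-Lipschitz with constant $2$. By compactness, there are $r_1>0$ and $\Gamma\ge2$ such that the following holds for $y\in\cK_0$ and $y'\in F(y)$. The branch of $F$ sending $y$ to $y'$ is defined on $\{|\zeta_y|<r_1\}$ and satisfies $|\zeta_{y'}\circ F|\le\Gamma|\zeta_y|$ there. Moreover, the other branches send this set outside $\{|\zeta_{y'}|<r_1\}$.

Fix an integer $T$ such that $Q:=2+T\log\Gamma$ satisfies $\log(4Q)\le\eta T$. Put $\epsilon:=r_1\Gamma^{-T}/6$. For $x_0\in C$ near $y_0$, follow the branches determined by $(y_i)$ and put $w_i:=\zeta_{y_i}(x_i)$. This identifies $B$ with a subset of $C$ on which $|w_i|\le2\epsilon$ for all $i$.

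For $jT\le N$ we define open sets $U_j\subset C$ and functions $\phi_j$ as follows:
$$\phi_0:=\log^+\frac{|w_0|}{2\epsilon},\qquad\phi_{j+1}:=\max\Big(2\phi_j,\ \log\frac{|w_{(j+1)T}|}{2\epsilon}\Big)\ \mbox{ on } U_j,\qquad U_j:=\{\phi_j<1\}.$$
On $U_j$ we have $|w_{jT}|<6\epsilon$. So the next $T$ maps $w_i$ are holomorphic on $U_j$ and bounded by $r_1$, and the definition makes sense. By induction, $\phi_j:U_j\to[0,1)$ is proper, continuous and subharmonic, and it vanishes on $B$. We also have $0\le\phi_{j+1}\le Q$ on $U_j$, and $U_{j+1}\subset\{\phi_j<1/2\}$.

Let $m_j$ be the mass of $\ddc\phi_j$ on $U_j$. The function $\phi_0$ is subharmonic and bounded on the part of $C$ lying in the chart. So the Chern--Levine--Nirenberg inequality bounds $m_0$ independently of $y_0$. Lemma \ref{lem:cond} gives $m_{j+1}\le4Qm_j$.

Finally, take $j:=\lfloor N/T\rfloor$ and apply Lemma \ref{lem:cond} to $w=|w_N|^2$ on $U_j$. Since $\omega_N\le c\,\ddc|w_N|^2$, we obtain
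$$\int_B\omega_N\le c\,m_j\le c\,(4Q)^{N/T}\le c\,e^{\eta N}.$$
\end{proof}

\end{document}
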